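\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\D}{\Delta}
\newcommand{\epv}{\varepsilon}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\UU}{\mathcal U}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\title[List edge-coloring of multigraphs]
{A Goldberg-Seymour bound for the list chromatic index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a multigraph with maximum degree $\D$, density $\Gamma$, chromatic
index $\chi'$ and list chromatic index $\ch'$. The Goldberg-Seymour theorem
gives $\chi'\le\max\{\D+1,\Gamma\}$. The List Edge-Coloring Conjecture asserts
that $\ch'=\chi'$, and Kahn proved in 2000 that $\ch'\le(1+o(1))\chi'$. We show
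that there is an absolute constant $c>0$ such that
$\ch'\le\max\{\D+\D^{1-c},\Gamma\}$ whenever $\D$ is large. Thus, for large
$\D$, the List Edge-Coloring Conjecture holds exactly for every multigraph with
$\chi'\ge\D+\D^{1-c}$, and it holds within $\D^{1-c}$ for all multigraphs. The
same bound holds for list total coloring, which proves Goldberg's total
coloring conjecture in this range. We also prove the List Edge-Coloring
Conjecture for all multigraphs whose chromatic index is large and at least
$|V(G)|^{20}$.
\end{abstract}

\maketitle

\section{Introduction}

All multigraphs in this paper are finite and have no loops. For a multigraph
$G$, we write $\D(G)$ for its maximum degree and $\chi'(G)$ for its chromatic
index. The {\it density} of $G$ is
\[
\Gamma(G)=\max\Big\{\Big\lceil\frac{2|E(G[U])|}{|U|-1}\Big\rceil:
U\subseteq V(G),\ |U|\ge3 \mbox{ and } |U| \mbox{ odd}\Big\},
\]
with $\Gamma(G)=0$ if $|V(G)|\le2$. Both $\D(G)$ and $\Gamma(G)$ are lower
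bounds for $\chi'(G)$. The inequality $\chi'(G)\le\max\{\D(G)+1,\Gamma(G)\}$
was conjectured by Goldberg~\cite{Goldberg73} and Seymour~\cite{Seymour79} and
proved by Chen, Jing and Zang~\cite{CJZ}. Chen, Hao, Yu and Zang~\cite{CHYZ}
gave a shorter, algorithmic proof.

It is natural to ask whether degree and density still govern the problem when
each edge has its own colors to choose from. The {\it list chromatic index}
$\ch'(G)$ is the least $k$ such that, whenever every edge $e$ is given a list
$L(e)$ of $k$ colors, $G$ has a proper edge-coloring in which each $e$ receives
a color from $L(e)$. The List Edge-Coloring Conjecture, which dates from the
1970s (see \cite{BKW}), states that $\ch'(G)=\chi'(G)$ for every multigraph
$G$. The proofs in \cite{CJZ,CHYZ} do not carry over to lists, because Kempe
exchanges do not respect them.

Galvin~\cite{Galvin} proved the conjecture for bipartite multigraphs. It is
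also known for some other structured classes, among them $1$-factorable planar
multigraphs~\cite{EG}, line-perfect multigraphs~\cite{PW},
multicircuits~\cite{Woodall} and certain nearly bipartite
multigraphs~\cite{PT}. For arbitrary multigraphs, Borodin, Kostochka and
Woodall~\cite{BKW} showed that $\ch'(G)\le\frac32\D(G)$, and Kahn~\cite{Kahn00}
showed that
\[
\ch'(G)\le(1+o(1))\max\{\D(G),\Gamma(G)\};
\]
see \cite{IS} for an algorithmic version. For simple graphs, the asymptotic
bound is from \cite{Kahn96}, and Molloy and Reed~\cite{MR} sharpened it to
$\D+O(\sqrt{\D}\log^4\D)$.

We remove the error from the density term in Kahn's theorem, and we obtain a
power saving in the degree term. The proof colors the vertices as well. A
{\it total coloring} consists of a proper vertex-coloring and a proper
edge-coloring such that no edge has the color of one of its ends. Let
$\chi''(G)$ and $\ch''(G)$ be the corresponding chromatic number and list
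chromatic number.

\begin{thm}\label{thm:main}
There are constants $c>0$ and $\D_0$ such that every multigraph $G$ with
$\D(G)\ge\D_0$ satisfies
\[
\ch'(G)\le\ch''(G)\le\max\{\D(G)+\D(G)^{1-c},\ \Gamma(G)\}.
\]
\end{thm}

Since $\max\{\D(G),\Gamma(G)\}\le\chi'(G)$, we obtain the following.

\begin{cor}\label{cor:main}
Let $G$ be a multigraph with maximum degree $\D\ge\D_0$. Then
$\ch'(G)\le\chi'(G)+\D^{1-c}$. If $\chi'(G)\ge\D+\D^{1-c}$, then
\[
\ch''(G)=\chi''(G)=\ch'(G)=\chi'(G).
\]
\end{cor}

Goldberg~\cite{Goldberg84} conjectured that $\chi''(G)=\chi'(G)$ whenever
$\chi'(G)\ge\D(G)+3$. Cao, Chen and Jing~\cite{CCJ} derived this from the
Goldberg-Seymour theorem when $\chi'(G)>|V(G)|$. Corollary~\ref{cor:main}
proves it, with lists and for any number of vertices, when $\D$ is large and
$\chi'(G)\ge\D+\D^{1-c}$. Some restriction is needed for the equality
$\ch''(G)=\chi''(G)$, as Noel~\cite{Noel} recently found a graph for which it
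fails.

Our second theorem needs no gap between $\chi'(G)$ and $\D(G)$.

\begin{thm}\label{thm:few}
There is a constant $K$ such that $\ch'(G)=\chi'(G)$ for every multigraph $G$
with $\chi'(G)\ge\max\{K,|V(G)|^{20}\}$.
\end{thm}

In particular, for each $n$, the List Edge-Coloring Conjecture has at most
finitely many counterexamples on $n$ vertices. We do not settle the whole
conjecture. It would allow $1$ in place of $\D(G)^{1-c}$ in our bound on
$\ch'(G)$, and for simple graphs Theorem~\ref{thm:main} does not improve on
\cite{MR}. The exponents in both theorems have not been optimized.

In Section 2, we partition a multigraph into small dense sets and outline the
proof. In Section 3, we prove an exact coloring lemma for multigraphs with few
vertices, which is the main new ingredient. In Section 4, we construct the
random matchings that are used between the dense sets. Both theorems are proved
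in Section 5.

We end this section with notation and two standard tools. For integers $a,b$,
let $[a,b]$ be the set of integers $i$ with $a\le i\le b$, and let $[b]=[1,b]$.
A {\it pair} is a set of two vertices, and the {\it pair of an edge} is its set
of ends. Edges with the same pair are {\it parallel}, and $\mu(e)$ is the number
of edges with the same pair as $e$, counting $e$. For a set $M$ of edges,
$V(M)$ is the set of their ends and $d_M(v)$ is the number of them incident
with $v$. An {\it $L$-coloring} is a proper edge-coloring from the lists
$L(e)$. A color {\it appears at} a vertex $v$ if it is used on $v$ or on an
edge incident with $v$. For a partition $\UU$ of $V(G)$, we obtain $G/\UU$ by
contracting each part to a vertex and deleting the edges inside the parts.

Suppose $Y$ is a function of independent random variables, and changing the
$j$th variable changes $Y$ by at most $c_j$. McDiarmid's inequality
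\cite{McDiarmid} states that, for $\lambda>0$,
\begin{equation}\label{eq:mcd}
\PP(|Y-\EE Y|\ge\lambda)\le2\exp\Big(-2\lambda^2\Big/\sum_jc_j^2\Big).
\end{equation}
The Local Lemma \cite{EL} concerns finitely many events, each of probability at
most $\rho$ and each mutually independent of all but at most $N\ge1$ of the
others. It states that if $4\rho N\le1$, then with positive probability none of
the events occurs.

\section{Dense sets and patterns}

We use two coloring theorems. The first is a weak form of the Goldberg-Seymour
theorem, which follows from the results of Scheide~\cite{Scheide} and of Chen,
Yu and Zang~\cite{CYZ}. Our proofs therefore do not depend on \cite{CJZ,CHYZ}.

\begin{thm}\label{thm:weakGS}
Every multigraph $J$ satisfies
$\chi'(J)\le\max\{\D(J)+\sqrt{\D(J)},\ \Gamma(J)\}$.
\end{thm}

The second goes back to \cite{Kahn96,MR}. In the form below, it is the special
case of a theorem of Delcourt and Postle \cite[Theorem 1.16]{DP} in which there
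are no forbidden configurations and the hypergraph has an edge
$\{e,(u,\alpha),(v,\alpha)\}$ for each $e=uv\in E(J)$ and $\alpha\in L(e)$.

\begin{thm}\label{thm:nibble}
There is a constant $\sigma>0$ such that the following holds for all large $D$.
Let $J$ be a multigraph with lists $L(e)$ such that $\mu(e)\le D^{0.95}$ and
$|L(e)|\ge(1+D^{-\sigma})D$ for every edge $e$. If, at each vertex, every color
lies in the lists of at most $D$ edges, then $J$ has an $L$-coloring.
\end{thm}

From now on, $k$ is an integer larger than a suitable absolute constant, and
asymptotic notation refers to $k\to\infty$. We set
\[
\kappa=\min\Big\{\frac1{1000},\frac\sigma2\Big\},\quad
\epv=k^{-\kappa},\quad \eta=\frac{\epv^2}{100},\quad
t=\lceil k^{0.6}\rceil,\quad g=\lceil k^{0.76}\rceil.
\]
A set $U\subseteq V(G)$ is {\bf dense} if $|U|$ is odd and
$2|E(G[U])|\ge(1-\eta)k(|U|-1)$. Every single vertex forms a dense set.
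Contracting such sets is a familiar step in edge-coloring; see
\cite{Seymour79,Plantholt}.

\begin{lemma}\label{lem:partition}
If $\D(G)\le(1-\epv)k$, then $V(G)$ has a partition $\UU$ into dense sets, each
of size at most $2/\epv$, such that $\D(G/\UU)\le(1-\epv)k$ and
$\chi'(G/\UU)\le\lceil(1-\eta)k\rceil$.
\end{lemma}

\begin{proof}
Choose a partition $\UU$ into dense sets with as few parts as possible. The
number of edges leaving a part $U$ is at most
\[
(1-\epv)k|U|-(1-\eta)k(|U|-1)=(1-\eta)k-(\epv-\eta)k|U|.
\]
The right side is therefore nonnegative, so $|U|\le2/\epv$. It is also at most
$(1-\epv)k$, which bounds $\D(G/\UU)$. If an odd number $j\ge3$ of parts
spanned at least $(1-\eta)k(j-1)/2$ edges of $G/\UU$, then their union would be
dense, contrary to the choice of $\UU$. Hence
$\Gamma(G/\UU)\le\lceil(1-\eta)k\rceil$. As
$(1-\epv)k+\sqrt k\le(1-\eta)k$, Theorem~\ref{thm:weakGS} completes the proof.
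\end{proof}

A {\bf pattern} is a set of disjoint pairs, and it {\it covers} the vertices in
these pairs. The pattern of a matching is the set of pairs of its edges. The
next lemma is an instance of the integer Carath\'eodory bound of Eisenbrand and
Shmonin~\cite{ES}, and we include their short argument.

\begin{lemma}\label{lem:patterns}
Let $H$ be a multigraph with $n$ vertices and $\chi'(H)\le k$. Then $E(H)$ can
be partitioned into $k$ matchings, possibly empty, that have at most
$n^2\log_2(k+1)$ distinct patterns.
\end{lemma}

\begin{proof}
Choose a partition into $k$ matchings with the fewest distinct patterns, say
$P_1,\ldots,P_r$, where $P_i$ occurs $k_i\ge1$ times. For $I\subseteq[r]$,
record $|I|$ and, for each pair $p$, the number of $i\in I$ with $p\in P_i$.
Since $r\le k$, there are at most $(k+1)^{n^2}$ possible records. If the lemma
fails, two distinct sets $I,I'$ have the same record. After deleting their
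common elements, we may assume that they are disjoint and nonempty.

Let $a=\min_{i\in I}k_i$. Subtract $a$ from $k_i$ for $i\in I$, and add $a$ to
$k_i$ for $i\in I'$. This changes neither $\sum_ik_i$ nor, for any pair $p$,
the sum $\sum_{i:\,p\in P_i}k_i$. So the new numbers also describe a partition
of $E(H)$ into $k$ matchings. It has fewer patterns, a contradiction.
\end{proof}

\begin{definition}\label{def:plan}
Let $H$ be a multigraph with $n\le k^{1/20}$ vertices and $\chi'(H)\le k$. A
{\bf plan} for $H$ is a partition of $E(H)$ as in Lemma~\ref{lem:patterns}; its
$k$ matchings are called {\bf classes}. Let $P_0,\ldots,P_q$ be the distinct
patterns and let $k_i$ be the number of classes with pattern $P_i$, indexed so
that $k_0$ is largest. We call $P_0$ the {\bf anchor}. The {\bf shares} of the
patterns are
\[
m_0=k_0-9qnt\qquad\mbox{and}\qquad m_i=k_i+9nt\quad(i\in[q]).
\]
\end{definition}

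We have $k_0\ge k/(q+1)\ge k^{0.9-o(1)}$ and $9qnt\le k^{0.75+o(1)}$. Hence the
shares are positive, their sum is $k$, and
\begin{equation}\label{eq:plan}
n^2\le t,\qquad m_0-2t\ge k_0-g,\qquad k_0(k_0-g)\ge3kg.
\end{equation}

Now suppose that $\chi'(G)\le k$ and $\D(G)\le(1-\epv)k$, and let $\UU$ be as
in Lemma~\ref{lem:partition}. An edge is {\bf outer} if its ends lie in
different parts. Let $d^*(v)$ be the number of outer edges at $v$. For each
$U\in\UU$ we have $|U|\le2/\epv\le k^{1/20}$, so we may fix a plan for $G[U]$.
Since $|U|$ is odd, each pattern $P_i$ of this plan leaves some vertex of $U$
uncovered. Fix one such vertex and call it the {\bf exit} of $P_i$. For
$v\in U$, let $\omega_v$ be the sum of $m_i/k$ over the patterns $P_i$ with
exit $v$. Thus $\sum_{v\in U}\omega_v=1$.

\begin{lemma}\label{lem:exit}
For every $v\in V(G)$, we have $\omega_v\ge d^*(v)/k+\epv/2$.
\end{lemma}

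\begin{proof}
Let $v\in U\in\UU$ and $H=G[U]$. For $u\in U$, let $r_u$ be the number of
classes whose pattern has exit $u$. Exactly $k-d_H(u)$ classes miss $u$, so
every term in the sum
\[
\sum_{u\in U}(k-d_H(u)-r_u)=k(|U|-1)-2|E(H)|\le\eta k|U|\le\epv k/50
\]
is nonnegative. Hence $r_v\ge k-d_H(v)-\epv k/50\ge d^*(v)+49\epv k/50$. By
\eqref{eq:plan} we have $k\omega_v\ge r_v-g$, and $g=o(\epv k)$.
\end{proof}

Here is an outline of the proof of Theorem~\ref{thm:main}. In each dense part,
we assign every color to a random pattern, with probabilities proportional to
the shares. Every pattern other than the anchor receives slightly more colors
than it needs. We use this surplus to color its classes so carefully that each
of them costs each pair of the anchor at most one color, rather than two. The
anchor is then left with enough colors, and no extra color is needed. This
works for any lists, and almost every color is used only on the pairs of its
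pattern. Such a color is free at the exit of its pattern.

The outer edges can use these free colors, and they have room to spare because
$\chi'(G/\UU)$ is well below $k$. However, an outer edge needs colors that are
free at both of its ends. So, for each color, we coordinate the exits of
different parts by a random matching of $G/\UU$. This matching is generated
locally, which allows us to apply the Local Lemma however large $G$ is.

\section{List-preserving colorings of matchings}

Fix a pattern $P$ in a multigraph with $n$ vertices, and a set $S_p$ of colors
for each $p\in P$. Let $M$ consist of the edges of a matching and at most one
vertex that this matching misses. An element of $M$ {\it meets} $p$ if it is a
vertex of $p$ or an edge with an end in $p$. An assignment of colors to $M$ is
{\bf safe} if, for each $p\in P$, at most one color of $S_p$ is used on the
elements meeting $p$. (Two such elements may use the same color of $S_p$.)

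The following lemma is in the spirit of the proof that even cycles are
$2$-choosable~\cite{ERT}. Its hypothesis allows an error $d$ in the sizes of
the sets, while its conclusion is exact.

\begin{lemma}\label{lem:safe}
Let $a,d$ be nonnegative integers with $a>2nd$, and suppose $|S_p|\le a+d$ for
all $p\in P$. For $x\in M$, let $A(x)$ be a set of colors, with $|A(x)|\ge a$
if $x$ is an edge and $|A(x)|>2nd$ if $x$ is a vertex. Then $M$ has a safe
assignment in which each $x$ receives a color from $A(x)$.
\end{lemma}

\begin{proof}
By shrinking the sets, we may assume that $|A(x)|=a$ for edges $x$ and that
$|A(x)|=2nd+1\le a$ for the vertex. Each $p\in P$ meets at most two elements of
$M$, and it imposes a condition only if it meets two. In that case, join these
two elements by a {\it link} labeled $p$. The links form paths and cycles on
$M$, where a cycle may have length two. The vertex in $M$, if there is one, is
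an end of a path. We may treat each component separately.

Suppose $p$ links $x$ to $y$, where $y$ is an edge. Call
$(\alpha,\alpha')\in A(x)\times A(y)$ {\it allowed} if $\alpha=\alpha'$ or
$\{\alpha,\alpha'\}\not\subseteq S_p$.

\medskip
{\it Claim}. There is an injection $f$ into $A(y)$, defined on all but at most
$d$ colors of $A(x)$, such that $(\alpha,f(\alpha))$ is always allowed.

\medskip
Map each color of $A(x)\cap S_p\cap A(y)$ to itself. Since
$|S_p|\le|A(y)|+d$, we have $|S_p\setminus A(y)|\le|A(y)\setminus S_p|+d$. So
all but at most $d$ colors of $(A(x)\cap S_p)\setminus A(y)$ can be mapped
injectively into $A(y)\setminus S_p$. Finally, map $A(x)\setminus S_p$
injectively to unused colors of $A(y)$, which is possible as
$|A(x)|\le|A(y)|$. This proves the claim.

\medskip
Consider a walk $x_1,x_2,\ldots$ along at most $2n$ links, in which all
elements after $x_1$ are edges. Apply the injections from the claim one after
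another, starting with the colors of $A(x_1)$. At most $d$ colors are lost at
each step, and $|A(x_1)|>2nd$. So there are colors $\alpha_j\in A(x_j)$ such
that every $(\alpha_j,\alpha_{j+1})$ is allowed for the link $p_j$ used in the
$j$th step. This deals with a path component, which we traverse starting from
the vertex in $M$ if it contains that vertex.

Now consider a cycle with $m$ elements, so $m\le n/2$. Walk around it three
times to obtain $\alpha_1,\ldots,\alpha_{3m}$. If
$\alpha_{m+1}=\cdots=\alpha_{2m}$, give this color to the whole cycle.
Otherwise, choose $j\in[m+1,2m-1]$ with $\alpha_j\ne\alpha_{j+1}$. One of these
two colors is not in $S_{p_j}$. If $\alpha_j\notin S_{p_j}$, use
$\alpha_{j-m+1},\ldots,\alpha_j$; otherwise use
$\alpha_{j+1},\ldots,\alpha_{j+m}$. Every link other than $p_j$ joins two
consecutive terms, and one end of the link $p_j$ has a color outside $S_{p_j}$.
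Hence the assignment is safe.
\end{proof}

Parallel edges may have different lists. The next lemma shows that it is
nevertheless enough to protect a single set of colors on each pair of the
anchor.

\begin{lemma}\label{lem:protect}
Let $L_1,\ldots,L_m$ be sets of $k$ colors, where $m\le k$ and
$m(m-g)\ge3kg$. Then there is a set $S\subseteq\bigcup_jL_j$ of $k$ colors with
the following property. If $B$ is a set of at most $2k$ colors such that
$|S\setminus B|\ge m$ and $|L_j\setminus B|\ge m-g$ for all $j$, then the sets
$L_j\setminus B$ have a system of distinct representatives.
\end{lemma}

\begin{proof}
For $I\subseteq[m]$, let $L_I=\bigcup_{j\in I}L_j$. By Hall's theorem, we need
$|L_I\setminus B|\ge|I|$ for all $I$. This is clear when $|I|\le m-g$, so we
only consider sets with $|I|>m-g$. Let $T$ be the set of colors that lie in at
least $g$ of the sets $L_j$. Then $T\subseteq L_I$ for every such $I$.

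\medskip
{\it Case} 1. $|T|<k-m$.

Let $S=L_1$. Each $L_j$ has more than $m$ colors outside $T$, and each of them
lies in fewer than $g$ sets. Hence $|L_I|\ge m(m-g)/g\ge3k$, and so
$|L_I\setminus B|\ge k\ge|I|$.

\medskip
{\it Case} 2. $|T|\ge k-m$.

If $|T|\ge k$, let $S$ consist of $k$ colors of $T$. Otherwise, let
$r=k-|T|\le m$. Each $L_j$ has at least $r$ colors outside $T$, so we can
choose distinct colors $\alpha_j\in L_j\setminus T$ for $j\in[r]$. Let
$S=T\cup\{\alpha_1,\ldots,\alpha_r\}$. Either way
$|S\setminus L_I|\le m-|I|$, and therefore
$|L_I\setminus B|\ge|S\setminus B|-(m-|I|)\ge|I|$.
\end{proof}

For the rest of this section, let $H$ be a multigraph with $n\le k^{1/20}$
vertices and with a plan as in Definition~\ref{def:plan}. Let every edge $e$
have a list $L(e)$ of exactly $k$ colors, and let $\Omega$ be a finite set
containing all colors under consideration. An {\bf anchor edge} is an edge in a
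class with pattern $P_0$. For $p\in P_0$, let $S_p$ be the set given by
Lemma~\ref{lem:protect} for the lists of the $k_0$ anchor edges with pair $p$.
The lemma applies by \eqref{eq:plan}.

\begin{definition}\label{def:balanced}
A map $\tau:\Omega\to[0,q]$ is {\bf balanced} if
$\big||S\cap\tau^{-1}(i)|-m_i\big|\le t$ whenever $i\in[0,q]$ and $S$ is one of
the sets $L(e)$, $e\in E(H)$, or $S_p$, $p\in P_0$.
\end{definition}

There are at most $k^2$ conditions in this definition. Hence, if the values
$\tau(\alpha)$ are independent and $\PP(\tau(\alpha)=i)=m_i/k$, then
\eqref{eq:mcd} gives
\begin{equation}\label{eq:balanced}
\PP(\tau\mbox{ is not balanced})\le2k^2\exp(-2t^2/k)\le\exp(-k^{1/5}).
\end{equation}

We now prove the exact coloring lemma. The vertex colors in it are chosen
before $\tau$ is known. For edge-coloring alone, one takes $W=\emptyset$.

\begin{lemma}\label{lem:exact}
Let $W\subseteq V(H)$ consist of vertices of degree at most $k-n$, and let
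$A(v)$ be a set of at least $k^{5/6}$ colors for each $v\in W$. Then the
vertices $v\in W$ can be given distinct colors from their sets $A(v)$ so that
the following holds. For every balanced map $\tau$, there are an $L$-coloring
of $H$ and a set $X$ of at most $k^{5/6}$ colors such that
\begin{itemize}
\item[(i)] no edge has the color of one of its ends in $W$, and
\item[(ii)] if a color $\alpha\notin X$ appears at a vertex $v$, then
$P_{\tau(\alpha)}$ covers $v$.
\end{itemize}
\end{lemma}

\begin{proof}
We color in three stages. Lemma~\ref{lem:safe} is always applied with $P=P_0$.

\medskip
{\it Stage} 1. Each $v\in W$ is missed by at least $n$ classes. So we can
choose distinct classes $M_v$, $v\in W$, such that $M_v$ misses $v$. We process
the vertices of $W$ one at a time, and let $Z$ be the set of colors used so
far. Each round will use at most $n$ colors, so $|Z|\le n^2$ throughout.

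If $M_v$ has pattern $P_0$, then $v$ lies in no pair of $P_0$. We give $v$ any
color from $A(v)\setminus Z$ and leave $M_v$ uncolored. Otherwise, we color
$M_v\cup\{v\}$ from the sets $L(e)\setminus Z$ and $A(v)\setminus Z$, safely
for the sets $S_p$. This is possible by Lemma~\ref{lem:safe} with $a=k-n^2$ and
$d=n^2$.

Different rounds use disjoint sets of colors. So the vertices of $W$ have
distinct colors, the partial edge-coloring is proper, and (i) holds so far.
From now on, $Z$ is the set of all colors used in Stage 1. Let $\tau$ be
balanced, and let $C_i=\tau^{-1}(i)\setminus Z$. Since $|Z|\le t$, we have
\begin{equation}\label{eq:sizes}
|L(e)\cap C_i|\ge m_i-2t\qquad\mbox{and}\qquad|S_p\cap C_i|\le m_i+t.
\end{equation}

\medskip
{\it Stage} 2. For each $i\in[q]$, we color the remaining classes with pattern
$P_i$ one at a time, using only colors from $C_i$. Start with
$S'_p=S_p\cap C_i$ for $p\in P_0$. We color each class safely for the current
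sets $S'_p$, and then delete one color from each nonempty $S'_p$. If the class
uses a color of $S'_p$ on an edge meeting $p$, we delete that color; otherwise
we delete an arbitrary one.

To see that this can be done, suppose that $j<k_i$ classes with pattern $P_i$
have been colored in this stage. Then $|S'_p|\le m_i+t-j$. The colors of $C_i$
have been used only on the pairs of $P_i$, and these pairs are disjoint. So an
edge $e$ of the next class is adjacent to only $j$ edges colored from $C_i$,
all parallel to $e$. By \eqref{eq:sizes}, at least $a:=m_i-2t-j$ colors of
$L(e)\cap C_i$ are available for $e$. As $a\ge9nt-2t>6nt$,
Lemma~\ref{lem:safe} applies with $d=3t$.

Every color of $S_p\cap C_i$ that now appears at a vertex of $p$ has been
deleted from $S'_p$. So there is at most one such color for each class colored
from $C_i$.

\medskip
{\it Stage} 3. Only the anchor edges remain. The pairs of $P_0$ are disjoint,
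so we may treat each $p\in P_0$ separately. Let $B$ be the set of colors that
appear at the vertices of $p$. Then $|B|\le2(k-k_0)+2\le2k$. Each of the
$k-k_0$ colored classes, together with its vertex if it was colored in Stage 1,
accounts for at most one color of $S_p\cap B$. Hence
\[
|S_p\setminus B|\ge k_0.
\]
No color of $C_0$ lies in $B$, and by \eqref{eq:sizes} and \eqref{eq:plan}
every list has at least $k_0-g$ colors in $C_0$. By Lemma~\ref{lem:protect},
the $k_0$ anchor edges with pair $p$ can be matched to distinct colors outside
$B$ from their lists.

We choose this matching as follows. First match $k_0-g$ of the edges greedily
to colors of $C_0$. Then enlarge the matching along augmenting paths, in the
bipartite graph between the edges and their available colors, until all $k_0$
edges are matched. A matched color stays matched during this process. So at
most $g$ colors outside $C_0$ are used on these edges.

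\medskip
We now have an $L$-coloring of $H$ satisfying (i). Let $X$ consist of $Z$ and
the colors outside $C_0$ that were used in Stage 3. Then
$|X|\le n^2+ng\le k^{5/6}$. A color $\alpha\notin X$ is used only on edges
whose pairs lie in $P_{\tau(\alpha)}$, so (ii) holds.
\end{proof}

\section{Local random matchings}

We first turn an edge-coloring into a random matching that is determined
locally and covers a predictable amount of any well-spread weight. The method
of merging matchings along short alternating paths comes from Arora, Frieze and
Kaplan~\cite{AFK} and from Chekuri, Vondr\'ak and Zenklusen~\cite{CVZ}. To keep
it local, we cut paths at the minima of random labels, as in \cite{SWA}.
Throughout this section, let
\[
b=\lceil2\log_2k\rceil,\qquad \ell=\lceil\epv^{-9}\rceil,\qquad \beta=\epv^7.
\]
For a weight function $w$ and a set $A$, we write $w(A)=\sum_{x\in A}w(x)$.

\begin{lemma}\label{lem:merge}
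Let $J$ be a multigraph and $h$ a positive integer with $\chi'(J)\le h\le k$.
There is a random matching $R_0$ of $J$, determined by independent variables
attached to the edges of $J$, such that
\begin{itemize}
\item[(i)] whether $e\in R_0$ depends only on the variables within distance
$2b\ell$ of $e$ in the line graph of $J$;
\item[(ii)] $(1-5b/\ell)/h\le\PP(e\in R_0)\le1/h$ for every edge $e$; and
\item[(iii)] for every nonnegative function $w$ on $V(J)$ with maximum at most
$k^{0.9}$ and sum at most $k$, there is a number $w_0$ such that
\[
\PP\big(|w(V(R_0))-w_0|>5bk/\ell\big)\le\exp(-k^{0.06}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We {\it merge} two matchings $M$ and $M'$ as follows. Give each edge of $J$ a
uniformly random real label between $0$ and $1$ and a fair coin, all
independent and used only for this merge. The components of the subgraph
$M\cup M'$ are paths and cycles. On every path with $\ell$ edges in
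$M\cup M'$, mark the edge with the smallest label. Then delete all marked
edges. Each remaining component has at most $\ell$ edges. In each of them, keep
either the edges of $M$ or the edges of $M'$, according to the coin of its edge
with the smallest label. The kept edges form a matching $M''$.

A marked edge $e$ has the smallest label on one of the at most two paths with
$\lceil\ell/2\rceil$ edges that start with $e$. So $e$ is marked with
probability at most $4/\ell$. Let $x(e)$ be the fraction of the two matchings
$M,M'$ that contain $e$. Given $M$ and $M'$, we have
\begin{equation}\label{eq:merge}
(1-4/\ell)x(e)\le\PP(e\in M'')\le x(e).
\end{equation}
Moreover, whether $e\in M''$ is determined by the part of $M\cup M'$ within
$2\ell$ steps of $e$, together with its labels and coins.

Take an $h$-edge-coloring of $J$. Form a sequence of $2^b\ge k^2$ matchings by
taking each color class $\lfloor2^b/h\rfloor$ times and adding empty matchings.
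Each edge lies in a fraction between $(1-1/k)/h$ and $1/h$ of them. In one
{\it round}, merge the first matching with the second, the third with the
fourth, and so on. After $b$ rounds one matching remains, and this is $R_0$.
Then (i) holds, and (ii) follows from \eqref{eq:merge} since $\ell\le k$.

For (iii), let $Y_j$ be the average of $w(V(M))$ over the matchings $M$ present
after $j$ rounds. Then $w_0:=Y_0$ is a constant and $Y_b=w(V(R_0))$. Condition
on the first $j-1$ rounds. By \eqref{eq:merge}, the mean of $Y_j$ differs from
$Y_{j-1}$ by at most $4k/\ell$.

Let $N$ be the number of merges in round $j$. Consider one of them, with input
$M,M'$. Only the variables of edges $f\in M\cup M'$ matter. Let $V_f$ be the
set of ends of the edges within $2\ell$ steps of $f$ in $M\cup M'$. Changing
the label and the coin of $f$ changes $Y_j$ by at most $c_f:=w(V_f)/N$. We have
$|V_f|\le5\ell$, and each vertex lies in at most $5\ell$ of the sets $V_f$ of
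this merge. Hence $c_f\le5\ell k^{0.9}$, and the sum of the $c_f$ over all $N$
merges is at most $5\ell k$. By \eqref{eq:mcd} with $\lambda=k/\ell$,
\[
\PP\big(|Y_j-Y_{j-1}|>5k/\ell\big)
\le2\exp\Big(-\frac{2k^{0.1}}{25\ell^4}\Big).
\]
Since $\ell^4=O(k^{0.036})$, summing over the $b$ rounds gives (iii).
\end{proof}

Now let $G$, $\UU$ and the numbers $\omega_v$ be as in Lemma~\ref{lem:exit}. An
outer edge $e$ is {\bf heavy} if $\mu(e)\ge k^{0.9}$ in $G$, and {\bf light}
otherwise. The next lemma describes the choices that we make for a single
color. The set $Q$ will be its set of exits, while $R$ and $F$ will determine
the heavy and the light edges that may use it.

\begin{lemma}\label{lem:onecolor}
There is a random triple $(Q,R,F)$, in which $Q\subseteq V(G)$ contains exactly
one vertex of each part, $R$ is a matching of heavy edges in $G[Q]$, and $F$ is
a set of light edges in $G[Q\setminus V(R)]$, such that
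\begin{itemize}
\item[(i)] $\PP(v\in Q)=\omega_v$ for every vertex $v$;
\item[(ii)] $\PP(e\in R)\ge(1+\eta/2)/k$ for every heavy edge $e$;
\item[(iii)] $\PP(e\in F)=\beta$ for every light edge $e$;
\item[(iv)] $\PP\big(d_F(u)>(1-\epv/10)\beta k\big)\le\exp(-k^{0.05})$ for
every vertex $u$; and
\item[(v)] the triple is determined by independent variables attached to the
parts, in such a way that $Q\cap U$ and the edges of $R\cup F$ with an end in a
part $U$ depend only on the variables within distance $\epv^{-10}$ of $U$ in
$G/\UU$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $J$ be the spanning subgraph of $G/\UU$ formed by the heavy edges. By
Lemma~\ref{lem:partition}, we can apply Lemma~\ref{lem:merge} to $J$ with
$h=\lceil(1-\eta)k\rceil$ and obtain $R_0$. {\it Release} each part
independently with probability $\gamma=\eta/10$. Let $R$ consist of the edges
of $R_0$ that meet no released part, regarded as edges of $G$. Since
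$b/\ell=o(\eta)$, every heavy edge $e$ satisfies
\begin{equation}\label{eq:marginal}
(1+\eta/2)/k\le\PP(e\in R)\le(1+2\eta)/k.
\end{equation}
This gives (ii).

Let $d'(v)$ be the number of light edges at $v$, and let
$\pi_v=\omega_v-\PP(v\in V(R))$. By Lemma~\ref{lem:exit} and
\eqref{eq:marginal},
\begin{equation}\label{eq:port}
\pi_v\ge d'(v)/k+\epv/4.
\end{equation}
A part $U$ contains at most one vertex of $V(R)$, so
$\sum_{v\in U}\pi_v=\PP(U\cap V(R)=\emptyset)$. Independently of all other
choices, let each part $U$ pick one of its vertices, where $v$ is picked with
probability $\rho_v=\pi_v/\sum_{u\in U}\pi_u\ge\epv/4$. Call the picked vertex
a {\it port} if $U\cap V(R)=\emptyset$. Then $v$ is a port with probability
$\pi_v$. Let $Q$ consist of $V(R)$ and the ports. This gives (i).

For vertices $u,v$ in different parts, let $\pi_{uv}$ be the probability that
both are ports. They are ports whenever their parts are released and pick $u$
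and $v$. Hence $\pi_{uv}\ge(\gamma\epv/4)^2\ge\beta$. Toss an independent coin
for each light edge $e=uv$, with success probability $\beta/\pi_{uv}$. Put $e$
in $F$ if its coin succeeds and both its ends are ports. This gives (iii).
Attach the variables of each outer edge to a part containing one of its ends.
Then (v) follows from Lemma~\ref{lem:merge}(i), as $2b\ell+3\le\epv^{-10}$.

It remains to prove (iv). Fix $u$. For each vertex $v$, let $a_v$ be the sum of
$\beta/\pi_{uv}$ over the light edges between $u$ and $v$. Then
$a_v\le k^{0.9}$ and $\sum_va_v\le k$. Let $Y$ be the sum of $a_v$ over all
ports $v$, and let $\lambda=6bk/\ell$. Note that $\lambda=o(\epv\beta k)$.

\medskip
{\it Claim} 1. There is a number $y$ with
$\PP(|Y-y|>\lambda)\le2\exp(-k^{0.06})$.

\medskip
For $U\in\UU$, let $w(U)=\sum_{v\in U}\rho_va_v$. This function on $V(J)=\UU$
satisfies the hypotheses of Lemma~\ref{lem:merge}(iii), and
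\[
\EE(Y\mid R_0)=w(\UU)-(1-\gamma)^2w(V(R_0)).
\]
So, except with probability $\exp(-k^{0.06})$, this conditional mean is within
$5bk/\ell$ of a fixed number $y$. Given $R_0$, the variable $Y$ is a sum of
independent terms, one for each edge of $R_0$ and one for each part that $R_0$
misses. Each term has a range of length at most $2k^{0.9}$, and these lengths
add up to at most $k$. By \eqref{eq:mcd}, $Y$ differs from its conditional mean
by more than $k/\ell$ with probability at most
$2\exp(-k^{0.1}/\ell^2)\le\exp(-k^{0.06})$. This proves Claim 1.

\medskip
{\it Claim} 2. $y+\lambda\le(1-\epv/8)\beta k$.

\medskip
We may assume $y>\lambda$. Let $I_u$ be the indicator of the event that $u$ is
a port. By Claim 1 and \eqref{eq:port},
\[
\beta d'(u)=\EE(YI_u)\ge(y-\lambda)\big(\pi_u-2\exp(-k^{0.06})\big)
\ge(y-\lambda)\big(d'(u)/k+\epv/5\big).
\]
As $d'(u)\le k$, we get
$y-\lambda\le\beta k/(1+\epv/5)\le(1-\epv/6)\beta k$. Since
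$\lambda=o(\epv\beta k)$, Claim 2 follows.

\medskip
Thus $Y\le(1-\epv/8)\beta k$, except with probability $2\exp(-k^{0.06})$. Given
the ports, $d_F(u)$ is either zero or a sum of at most $k$ independent
indicators with mean $Y$. By \eqref{eq:mcd}, it exceeds $Y+\epv\beta k/40$ with
probability at most $2\exp(-\epv^{16}k/800)$. This proves (iv).
\end{proof}

\section{Conclusion}

We first prove Theorem~\ref{thm:few}. Let $k=\chi'(G)$ be large, suppose
$|V(G)|\le k^{1/20}$, and give each edge a list of $k$ colors. Fix a plan for
$G$. By \eqref{eq:balanced}, a balanced map exists. So Lemma~\ref{lem:exact},
with $H=G$ and $W=\emptyset$, gives an $L$-coloring of $G$. Hence
$\ch'(G)=\chi'(G)$. \qed

\medskip
We now prove Theorem~\ref{thm:main} with $c=\kappa/2$. Let $\D=\D(G)$ be large,
and let
\[
k=\max\{\lfloor\D+\D^{1-c}\rfloor,\ \Gamma(G)\}.
\]
By Theorem~\ref{thm:weakGS}, $\chi'(G)\le k$. Since
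$\Gamma(G)\le\lceil3\D/2\rceil$, we have $k\le2\D$. Hence
$\epv k=k^{1-2c}\le\D^{1-c}-1\le k-\D$, that is, $\D\le(1-\epv)k$. Give every
vertex and edge $x$ of $G$ a list $L(x)$ of $k$ colors, and let $\Omega$ be the
union of the lists. We construct a total coloring from these lists.

\medskip
{\bf Step 1}. Take the partition $\UU$ from Lemma~\ref{lem:partition}. For each
part $U$, fix a plan for $G[U]$ and its exits as in Section 2, and fix the sets
$S_p$ as in Section 3.

Color the vertices one part at a time. When we reach $U$, let $A(v)$, for
$v\in U$, consist of the colors of $L(v)$ that are not yet used on a neighbor
of $v$. Then $|A(v)|\ge\epv k\ge k^{5/6}$, and $\D\le k-|U|$. Color the
vertices of $U$ by Lemma~\ref{lem:exact} with $H=G[U]$ and $W=U$. This produces
a proper vertex-coloring of $G$.

\medskip
{\bf Step 2}. For each $\alpha\in\Omega$, take an independent copy
$(Q_\alpha,R_\alpha,F_\alpha)$ of the triple in Lemma~\ref{lem:onecolor}. For
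each part $U$, define $\tau_U(\alpha)$ as follows, using a new independent
variable attached to $U$. If $Q_\alpha\cap U=\{v\}$, choose a pattern $P_i$ of
$U$ with exit $v$, where $P_i$ has probability $m_i/(k\omega_v)$, and set
$\tau_U(\alpha)=i$. By Lemma~\ref{lem:onecolor}(i),
$\PP(\tau_U(\alpha)=i)=m_i/k$. For a fixed $U$, these values are independent
over $\alpha\in\Omega$.

For an outer edge $e$, let
\[
L'(e)=\begin{cases}
\{\alpha\in L(e):\mbox{$R_\alpha$ has an edge with the same pair as $e$}\}
&\mbox{if $e$ is heavy,}\\
\{\alpha\in L(e):e\in F_\alpha\}&\mbox{if $e$ is light.}
\end{cases}
\]
Let $D=(1-\epv/10)\beta k$. We claim that, with positive probability,
\begin{itemize}
\item[(a)] $\tau_U$ is balanced for every part $U$;
\item[(b)] $|L'(e)|\ge\mu(e)+2k^{5/6}$ for every heavy edge $e$;
\item[(c)] $|L'(e)|\ge\beta k-k^{5/6}$ for every light edge $e$; and
\item[(d)] $d_{F_\alpha}(u)\le D$ whenever $\alpha$ is in the list of an edge
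at the vertex $u$.
\end{itemize}

Each individual condition fails with probability at most $\exp(-k^{0.05})$. For
(a) this follows from \eqref{eq:balanced}, and for (d) from
Lemma~\ref{lem:onecolor}(iv). For (b) and (c) it follows from \eqref{eq:mcd},
because $|L'(e)|$ is a sum of $k$ independent indicators. Its mean is $\beta k$
if $e$ is light, and at least $(1+\eta/2)\mu(e)\ge\mu(e)+3k^{5/6}$ if $e$ is
heavy.

Associate each condition with a part, namely $U$ in (a), a part containing an
end of $e$ in (b) and (c), and the part containing $u$ in (d). At most $k^3$
conditions are associated with any part. By Lemma~\ref{lem:onecolor}(v), each
condition depends only on variables within distance $\epv^{-10}\le k^{0.01}$ of
its part. As $\D(G/\UU)\le k$, each condition shares variables with at most
$k^{2k^{0.01}+4}\le\exp(k^{0.02})$ others. The claim now follows from the Local
Lemma. Fix an outcome that satisfies (a)--(d).

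\medskip
{\bf Step 3}. By (a) and the choice of the vertex colors,
Lemma~\ref{lem:exact} extends the coloring to the edges of every $G[U]$, with
an exceptional set $X_U$ of at most $k^{5/6}$ colors. For an outer edge $e$
between parts $U$ and $U'$, let $L''(e)=L'(e)\setminus(X_U\cup X_{U'})$.

Let $\alpha\in L''(e)$, and let $v\in U$ be an end of $e$. Then
$v\in Q_\alpha$, so $v$ is the exit of $P_{\tau_U(\alpha)}$ and is not covered
by this pattern. By Lemma~\ref{lem:exact}(ii), $\alpha$ does not appear at $v$.
It therefore suffices to find an $L''$-coloring of the outer edges.

\medskip
{\bf Step 4}. By (b), every heavy edge $e$ has $|L''(e)|\ge\mu(e)$. So we can
greedily give distinct colors to the heavy edges on each pair. Each $R_\alpha$
is a matching, and no edge of $F_\alpha$ meets $V(R_\alpha)$. Hence
$L''(e)\cap L''(f)=\emptyset$ whenever $e$ is heavy and $f$ is an outer edge
with exactly one end in common with $e$. Thus the heavy edges are properly
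colored, and they place no restriction on the light edges.

\medskip
{\bf Step 5}. We have $D\ge k^{0.99}$. So every light edge $e$ satisfies
$\mu(e)<k^{0.9}\le D^{0.95}$. By (c) and since $\kappa\le\sigma/2$, it also
satisfies
\[
|L''(e)|\ge\beta k-3k^{5/6}\ge(1-\epv/20)\beta k\ge(1+\epv/20)D
\ge(1+D^{-\sigma})D.
\]
By (d), each color lies in the lists $L''(e)$ of at most $D$ light edges at any
vertex. Theorem~\ref{thm:nibble} now gives an $L''$-coloring of the light
edges.

\medskip
All vertices and edges of $G$ are now colored from their lists. Hence
$\ch'(G)\le\ch''(G)\le k$, which proves Theorem~\ref{thm:main}. \qed

\end{document}
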